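\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\B}{\mathcal{B}}
\newcommand{\GB}{\Gamma\backslash\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\breve{\mathcal{O}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\gal}{\mathbf{c}}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title{Sharp topological overlap for finite quotients of Bruhat--Tits buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Evra proved that finite quotients of Bruhat--Tits buildings of dimension $d\ge2$ are geometric expanders when the residue field is large. We prove an explicit overlap bound for arbitrary continuous maps. It exceeds $55^{-d}$ over every residue field, and it tends to the optimal value $(d+1)!/(d+1)^{d+1}$ as the residue field grows. The only buildings left out are those of $SL_3(\mathbb{Q}_p)$.
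\end{abstract}

\section{Introduction}
We study the following invariants, which go back to Gromov \cite{G}.

\begin{dfn}
Let $X$ be a finite pure $d$-dimensional complex. Its \emph{topological overlap} $c_{top}(X)$ is the largest $\epsilon$ such that, for every continuous $f:X\to\R^d$, some point lies in the images of at least an $\epsilon$-fraction of the closed chambers ($d$-faces). The \emph{geometric overlap} $c_{geo}(X)\ge c_{top}(X)$ is defined in the same way, using only maps that are affine on faces and injective on vertices.
\end{dfn}

For complete complexes, positive lower bounds are due to B\'ar\'any \cite{B} and Gromov \cite{G}. Bukh, Matou\v{s}ek and Nivasch \cite{BMN} gave the asymptotic upper bound
\[
\epsilon_d=\frac{(d+1)!}{(d+1)^{d+1}},
\]
and Norin \cite{N} has recently determined the sharp asymptotic constant for these complexes.

For bounded degree complexes, Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP} bounded $c_{geo}$ from below on quotients of $\tilde A_d$-buildings. Evra \cite{E} obtained $c_{geo}\ge\epsilon(d)$ for all types, assuming that the order $q$ of the residue field is odd and at least $q_0(d)$, and that the injectivity radius is large. His $\epsilon(d)$ is half the $(d+1)$-st power of Pach's constant. See also Oppenheim \cite{O}. Topological overlap was proved for proper skeleta of such quotients, again for large $q$, in \cite{KKL,EK} by means of \cite{DKW}. For $k$-skeleta, Dikstein and Dinur \cite{DD} reached the constant $\exp(-O(k^7\log k))$.

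We determine the best constant in Evra's theorem. The lower bound holds for continuous maps of the whole quotient, and is positive for every $q$.

\begin{thm}\label{main}
Let $F$ be a non-archimedean local field with residue field of order $q$. Let $G$ be an absolutely almost simple $F$-group of rank $d\ge2$, with building $\B$. Exclude the case where $F=\mathbb{Q}_p$ and $G$ is isogenous to $SL_3$. Put
\[
\mu=1-\frac{\kappa+q/\kappa}{q+1},\qquad
\kappa=\begin{cases}q^{d/(2d+2)}&\text{if $d$ is even and $G$ is isogenous to $SL_{d+1}$,}\\ q^{1/2}&\text{otherwise.}\end{cases}
\]
Then every cocompact lattice $\Gamma\le G(F)$ acting freely on $\B$ satisfies
\[
c_{top}(\GB)\ \ge\ \frac{(d+1)!}{(d+1)^{d+1}}\;\mu^d .
\]
\end{thm}

\begin{cor}\label{sharp}
Let $X=\GB$ be as in Theorem \ref{main}.\\
1) For every $q$, $c_{top}(X)\ge55^{-d}$.\\
2) Fix $d$, and assume that $\Gamma$ preserves types and $X$ is simplicial. Then $c_{top}(X)$ and $c_{geo}(X)$ tend to $\epsilon_d$ as $q\to\infty$, uniformly in $G$ and $\Gamma$. For a fixed building, $c_{geo}(X)\le\epsilon_d+o(1)$ as $X$ grows, so exponential decay in $d$ is unavoidable for every $q$.
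\end{cor}

Absolute simplicity is no restriction: each building considered in \cite{E} belongs to an absolutely almost simple group over a finite extension of the field. For $SL_3(\mathbb{Q}_p)$ our proof breaks down at Lemma \ref{choice}, and we claim nothing in that case.

The proof has two parts. The first is a criterion for overlap: it suffices to find, for each small set $S$ of chambers, a piecewise linear function that is convex in a suitable sense and negative at the centres of the chambers of $S$. The convexity is modelled on Cartwright's tropical complexes \cite{Ca}. The criterion rests on a vanishing theorem in the spirit of Adiprasito and Bj\"orner \cite{AB}, proved by a variant of Garland's method \cite{Ga,DJ,GO}.

The second part produces the functions. We realize $\GB$ as the dual complex of a normal crossings divisor in a smooth formal scheme of dimension $d+1$, so that chambers become points. Counting dimensions gives a section of a line bundle that vanishes to high order on $S$, and its Newton polyhedra give the function. The divisor is a union of Deligne--Lusztig varieties, as in \cite{GH}. Over function fields, thickenings of this kind occur in the theory of local shtukas \cite{HV}. To treat all local fields we adapt the nilpotence argument from the theory of displays \cite{Z,BP}.

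\subsection{Organization of the paper}
Section \ref{conv} proves the overlap criterion. Section \ref{build} constructs the formal scheme. Section \ref{count} computes intersection numbers, counts sections, and completes the proofs.

Throughout, $N=d+1$ and $[d]=\{0,\dots,d\}$. A \emph{wall} is a $(d-1)$-face, and $X(d)$ is the set of chambers. The \emph{cotype} of a face is the set of types missing from it. Unions of faces are written by juxtaposition.

\section{Convex functions and Garland's method}\label{conv}
Let $X$ be a finite pure simplicial complex of dimension $d\ge2$, with a type function to $[d]$ that is bijective on each chamber. Let $\Lambda=(\lambda_{ij})_{i,j\in[d]}$ be a nonnegative matrix with zero diagonal, and put $A=\mathrm{Id}-\Lambda$. We assume:
\begin{enumerate}
\item[(A1)] Neither $X$ nor any of its links has reduced real homology below its dimension.
\item[(A2)] We are given a positive vector $a$ with $Aa>0$. Hence each principal submatrix satisfies $A_I^{-1}=\sum_n\Lambda_I^n\ge \mathrm{Id}$ entrywise.
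\item[(A3)] For each face of cotype $\{i,j\}$, the following quadratic form has at most one positive eigenvalue:
\begin{equation}\label{form}
\sum_{uv}\big(2x_ux_v-\lambda_{ji}x_u^2-\lambda_{ij}x_v^2\big).
\end{equation}
The sum is over the edges of the link, with $u$ of type $i$ and $v$ of type $j$.
\end{enumerate}
The cone $\hat X$ over $X$ is a union of orthants $\R_{\ge0}^{N}$, one for each chamber. We identify $X$ with its set of rays. Let $n_i\in\R^N$ be the $i$-th row of $A$. The \emph{centre} $o_\sigma$ of a chamber $\sigma$ is the point $o=(1/a_0,\dots,1/a_d)$ of its orthant.

\begin{dfn}
A function $h:\hat X\to\R$ is \emph{convex} if its restriction $h_\sigma$ to each orthant is a maximum of finitely many linear forms, and for each wall $\rho$, of cotype $i$,
\begin{equation}\label{kirch}
\sum_{\sigma\supset\rho}\partial_{n_i}h_\sigma\ge0\quad\text{at generic points of the cone over }\rho .
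\end{equation}
\end{dfn}
Sums and maxima of finitely many convex functions are convex.

\begin{thm}\label{criterion}
Suppose that for every set $S$ of fewer than $M$ chambers there is a convex function that is negative at $o_\sigma$ for all $\sigma\in S$. Then $c_{top}(X)\ge M/|X(d)|$.
\end{thm}

\subsection{Subdivisions}
Let $\Sigma$ be obtained from $X$ by successive stellar subdivisions of edges. Represent each vertex by a vector on its ray, and extend functions on vertices linearly over cones. Any finite family of convex functions is linear on the cones of some such $\Sigma$. Indeed, for each hyperplane in an orthant where two linear pieces agree, one subdivides the edges that cross it.

For a chamber $\sigma$ of $\Sigma$ put $w(\sigma)=|\det\sigma|^{-1}$. For a wall $\rho$ of $\Sigma$, consider the vector $\sum_{u\in\lk\rho}w(\rho u)u\in\R^N$. If $\rho$ is interior to a chamber of $X$, this vector lies in the span of $\rho$. If $\rho$ lies in a wall of $X$ of cotype $i$, project it to that span along $n_i$. In both cases write the result as $\sum_{v\in\rho}c(\rho,v)v$, and put
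\[
\beta_h(\rho)=\sum_{u\in\lk\rho}w(\rho u)h(u)-\sum_{v\in\rho}c(\rho,v)h(v).
\]
Up to a positive factor depending only on $\rho$, this is the jump in slope of $h$ in the first case, and the sum \eqref{kirch} in the second. Thus $h$ is convex if and only if $\beta_h\ge0$.

For a face $\tau$ of $\Sigma$, let $I$ be the cotype of the smallest face of $X$ containing it. A linear form on $\R^N$, viewed as a function on $\hat X$, is \emph{$\tau$-flat} if it kills $n_i$ for all $i\in I$. Such forms have $\beta=0$ on the walls containing $\tau$. They take arbitrary values on the vertices of $\tau$, because $A_I$ is invertible.

If $\dim\tau=d-2$, define a symmetric form on the functions on $\lk\tau$, extended by zero, by
\[
Q_\tau(x,y)=\sum_{u\in\lk\tau}x(u)\beta_y(\tau u).
\]
The first part of the next lemma is an ampleness condition like that of \cite{AHK}.

\begin{lem}\label{subdiv}
1) There is a function $\psi$ with the following property. For every face $\tau$ of $\Sigma$, possibly empty, there is a $\tau$-flat $y$ such that $\psi_\tau=\psi-y$ vanishes on $\tau$ and is positive on $\lk\tau$. In particular $\beta_\psi>0$.\\
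2) Each $Q_\tau$ has at most one positive eigenvalue.
\end{lem}

\begin{proof}
1) On $X$ take $\psi=\sum a_ix_i$. Then $\psi_\tau=\sum_{i\in I}c_ix_i$, where $c=A_I^{-1}(Aa)_I>0$. When an edge $u_1u_2$ is subdivided at $e$, lower the value of $\psi$ at $e$ by a small $\delta>0$. For faces not containing $e$, the old $y$ still works.

If $e\in\tau$, start from the form $y$ of the old face $(\tau\setminus e)\cup\{u_1,u_2\}$, which has the same $I$. Add $\delta y'$, where $y'$ is flat, vanishes on $\tau\setminus e$, equals $-1$ at $e$, and is negative at each $u_j\notin\tau$. This works for small $\delta$.

2) Here $|I|\le2$. On the quotient by the span of $\tau$, use as coordinates the $x_i$ with $i\in I$, together with $2-|I|$ flat forms vanishing on $\tau$. The star of $\tau$ becomes a two-dimensional fan. Its support has a standard fan made of quadrants, whose form is \eqref{form} up to a positive factor.

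For $|I|=2$ the standard fan is the cone over a link of $X$, and (A3) applies. Otherwise each flat coordinate contributes two vertices $\pm$, the graph is complete bipartite, and the $\lambda$'s are zero. Again there is only one positive eigenvalue.

The two fans have a common refinement, so it suffices to check that inserting a ray $u$ preserves the number of positive eigenvalues. On the old piecewise linear functions the form is unchanged. They are orthogonal to the indicator of $u$, because they do not bend at $u$. That indicator has negative square, since it is strictly concave at $u$.
\end{proof}

\subsection{A vanishing theorem}
\begin{pro}\label{vanish}
Let $\tau$ be a face of $\Sigma$, possibly empty, with $e=\dim\lk\tau\ge0$. Suppose that $h$ vanishes on $\tau$ and that $\beta_h>0$ on all walls containing $\tau$. Let $K$ be the subcomplex of $\lk\tau$ induced on the vertices where $h>0$. Then $\tilde H_j(K;\R)=0$ for $-1\le j<e$.
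\end{pro}

\begin{proof}
We use induction on $e$. If $e=0$, then $\sum_u w(\tau u)h(u)>0$, so $K$ is nonempty. Let $e\ge1$.

Lower the values of $h$ on $\lk\tau$ slightly and generically, preserving $K$ and the hypotheses. As $t$ increases from $0$, the positive subcomplex of $h+t\psi_\tau$ grows from $K$ to $\lk\tau$, one vertex at a time. A vertex $u$ enters when this function vanishes on $\tau u$. It is attached as a cone over the positive subcomplex of $\lk(\tau u)$, which by induction is acyclic below degree $e-1$. Hence $H_j(\lk\tau,K)=0$ for $j<e$. Condition (A1) is invariant under subdivision, so $\tilde H_j(K)=0$ for $j<e-1$.

For the remaining degree, rescale the vectors representing the vertices of $K$ so that $h=1$ on them. As $h\le0$ on the rest of the link, every $(e-1)$-face $\rho$ of $K$ satisfies
\begin{equation}\label{pos}
\beta_{1_K}(\tau\rho)\ge\beta_h(\tau\rho)>0 .
\end{equation}
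Represent a class in $\tilde H^{e-1}(K)$ by a cocycle $\alpha$ orthogonal to the coboundaries, with respect to the weights $\beta_\psi(\tau\rho)$. For an $(e-2)$-face $\xi$ of $K$, define $\alpha_\xi$ on $\lk(\tau\xi)$ by $\alpha_\xi(u)=\alpha(u\xi)$ if $u\in K$, and by zero otherwise.

Orthogonality says that $Q_{\tau\xi}(\alpha_\xi,\psi_{\tau\xi})=0$. Since $Q_{\tau\xi}(\psi_{\tau\xi},\psi_{\tau\xi})>0$, Lemma \ref{subdiv} gives $Q_{\tau\xi}(\alpha_\xi,\alpha_\xi)\le0$. On the other hand, each $e$-face $\sigma$ of $K$ satisfies
\[
(\delta\alpha)(\sigma)^2=\sum_{\rho\subset\sigma}\alpha(\rho)^2-2\sum_{\xi=\sigma\setminus\{u,v\}}\alpha_\xi(u)\alpha_\xi(v).
\]
Multiply by $w(\tau\sigma)$, sum over $\sigma$, and use $\delta\alpha=0$. This gives
\[
\sum_\xi Q_{\tau\xi}(\alpha_\xi,\alpha_\xi)=\sum_\rho\beta_{1_K}(\tau\rho)\,\alpha(\rho)^2 .
\]
By \eqref{pos}, $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
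Call $S$ small if $|S|<M$, and let $g_S$ be the given convex function. Choose $\Sigma$ so that all the functions $\max_{S'\supseteq S}g_{S'}$, with $S'$ small, are linear on its cones. Put
\[
h_S=\max_{S'\supseteq S}g_{S'}+\delta\psi ,
\]
with a single $\delta>0$ so small that $h_S(o_\sigma)<0$ whenever $\sigma\in S$. Let $K_S\subseteq\Sigma$ be the positive subcomplex of $h_S$. It decreases as $S$ grows. By Proposition \ref{vanish}, it is nonempty and acyclic below degree $d$.

Let $X_S$ be the union of the closed chambers not in $S$. We construct one continuous map $r:X\to X$ with $r(K_S)\subseteq X_S$ for all small $S$. For a nonempty face $\tau$ of $X$ of cotype $I$, put
\[
o_\tau=o-\sum_{i\in I}c_in_i,\qquad c=(A_I^{t})^{-1}o_I\ge0 .
\]
This point is interior to the cone over $\tau$. The function $\bar h=\sum_{\sigma\supseteq\tau}(h_S)_\sigma$ is convex on the orthant. For $i\in I$ it has $\partial_{n_i}\bar h\ge0$ on the facet $x_i=0$. Every line in direction $n_i$ through an interior point enters the orthant through that facet, so $\partial_{n_i}\bar h\ge0$ throughout. Thus $\bar h(o_\tau)\le\bar h(o)$. In particular, $h_S(o_\tau)<0$ if $\tau\notin X_S$.

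The points $o_\tau$ define a barycentric subdivision. Write a point as $\sum c_jo_{\tau_j}$, with $\tau_0\subset\dots\subset\tau_d$ and $\sum c_j=1$. The faces of this flag lying in $X_S$ form an initial segment. On $K_S$ that segment has positive total weight, by convexity of $h_S$. By compactness the weight is at least some $\delta'\in(0,1]$ independent of $S$. Define $r$ by replacing each partial sum $s=c_0+\dots+c_j$ with $\min(1,s/\delta')$.

Now suppose that $f:X\to\R^d$ covers every point by fewer than $M$ chambers. Take a fine triangulation $\mathcal T$ of a $d$-simplex containing $f(X)$. For $\Delta\in\mathcal T$, let $S(\Delta)$ be the set of chambers whose images meet the open star of $\Delta$. If $\mathcal T$ is fine enough, all these sets are small. The complexes $K_{S(\Delta)}$ increase with $\Delta$. By induction on skeleta, there is an augmentation preserving chain map $C_*(\mathcal T;\R)\to C_*(\Sigma;\R)$ sending each $\Delta$ into $K_{S(\Delta)}$.

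Compose it with subdivision and a simplicial approximation of $f\circ r$. Since $fr(K_{S(\Delta)})$ misses the open star of $\Delta$, the resulting endomorphism of $C_*(\mathcal T;\R)$ has zero diagonal. But it preserves the augmentation, so its Lefschetz number is $1$. This contradicts the Hopf trace formula.
\end{proof}

\section{Bruhat--Tits buildings and Deligne--Lusztig varieties}\label{build}
Let $G$ be as in Theorem \ref{main}, and simply connected. If $G=SL_3$, then $F\ne\mathbb{Q}_p$, so $F$ is a finite separable extension, either totally ramified or unramified, of a proper subfield. In this case, for the present section, we replace $F$ by that subfield and $G$ by its Weil restriction. This changes neither $G(F)$ nor $\B$.

Let $\cO$ be the ring of integers of $F$ and $\pi$ a uniformizer. Let $\breve F$ be the completed maximal unramified extension, with integers $\bO$, residue field $k$ and Frobenius $\phi$. We use the following standard facts \cite{T,BT}.
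\begin{enumerate}
\item \textbf{Descent.} The faces of $\B$ correspond to the $\phi$-stable faces of the building $\breve\B$ of $G(\breve F)$. The types in $\B$ correspond to the $\phi$-orbits of simple affine reflections. We fix a $\phi$-stable chamber $C$ in a $\phi$-stable apartment.
\item \textbf{Parahorics.} The face of $C$ of cotype $I\subsetneq[d]$ has stabilizer $\cP_I(\bO)$, where $\cP_I$ is a smooth affine $\cO$-group with connected fibres. The chambers of $\breve\B$ containing this face form the flag variety of the reductive quotient $\bar G_I$. The Iwahori group $\cI=\cP_\emptyset$ is the dilatation of $\cP_I$ along the preimage of a Borel subgroup of $\bar G_I$.
\item \textbf{Extension.} A morphism between the generic fibres of smooth affine $\bO$-schemes extends over $\bO$ if it maps $\bO$-points to $\bO$-points \cite[1.7]{BT}.
\item \textbf{Root groups.} A nontrivial element of a root group fixes, in the apartment, exactly a half-space bounded by a reflecting hyperplane. It fixes all chambers containing an interior vertex of this half-space.
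\end{enumerate}

\subsection{Choosing a Coxeter element}
Choose one simple reflection from each $\phi$-orbit, and order them $s_0,\dots,s_d$. Let $\alpha_i$ be the corresponding simple affine roots. Choose morphisms $y_i$ from $\A^1_{\bO}$ to the root group scheme of $-\alpha_i$, with $y_i(0)=1$, which reduce to isomorphisms onto the corresponding root subgroup of $\bar G_I$ for $I\ni i$. Put
\[
b(t)=y_0(t_0)\cdots y_d(t_d).
\]

\begin{lem}\label{choice}
The reflections and their order can be chosen so that
\[
E(t,c)=b(t+\pi c)\,b(t)^{-1}
\]
is a morphism $\A^{2N}_{\bO}\to\cI$.
\end{lem}

\begin{proof}
By the extension property, we must show that $E(t,c)$ fixes $C$ for $t,c\in\bO^N$.

If the $s_i$ generate a finite group, then $b$ is a morphism to a parahoric group scheme over $\bO$, in which $E(t,c)$ reduces to $1$. This covers every choice when $\phi$ acts nontrivially on a connected diagram. It also covers the unramified restriction of $SL_3$, whose diagram is a union of triangles. There we take $s_0,s_1$ in one triangle and $s_2$ in another.

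Otherwise the $s_i$ are all the simple reflections. Let $v$ be the vertex of $C$ of type $d$, and put
\[
u=y_0(t_0)\cdots y_{d-1}(t_{d-1}),\qquad y=y_d(t_d+\pi c_d)\,y_d(t_d)^{-1}.
\]
The action of $u$ on the link of $v$ depends only on $t$ modulo $\pi$. So it suffices to show that $y$ fixes $v$ and $uyu^{-1}$ fixes $C$. Note that $y$ is a root group element fixing $C$.

If the type is not $\tilde A_d$, take for $s_d$ a node whose coefficient in the highest root is at least $2$, using the reduced root system of the affine Weyl group. Then no reflecting hyperplane through $v$ is parallel to that of $s_d$, so $y$ acts trivially on the link of $v$.

For $SL_N$ we may take $y=1+c_dE_{1N}$, and $u$ is a product of lower triangular matrices $1+x_jE_{j+1,j}$, $1\le j<N$. If $N\ge4$, put the factors $j=1$ and $j=N-1$ first. Then $ue_1\in\langle e_1,e_2\rangle$ and $e_N^*u^{-1}\in\langle e_{N-1}^*,e_N^*\rangle$, so $uyu^{-1}$ is upper triangular.

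Finally, for a totally ramified restriction of $SL_3$, we have $y=1+(\pi/\varpi)c_dE_{13}$, where $\varpi$ is a uniformizer of the original field. This acts trivially on the link of $v$.
\end{proof}

Fix such a choice. A \emph{gallery} will mean a sequence $(C_0,\dots,C_N)$ of chambers of $\breve\B$ in which $C_i$ and $C_{i+1}$ are equal or $s_i$-adjacent. For $t\in\bO^N$, let $\gal(t)$ be the gallery with
\[
C_i=\big(y_i(t_i)\cdots y_d(t_d)\big)^{-1}C .
\]
By Lemma \ref{choice}, applied with initial coordinates set to zero, $\gal(t)$ depends only on $t$ modulo $\pi$. By descending induction on $i$, it also determines $t$ modulo $\pi$.

\subsection{The strata}
For a nonempty face $\tau$ of $\B$, of cotype $I$, let $D_\tau$ be the variety of galleries of chambers containing $\tau$ with $C_N=\phi(C_0)$. It is the compactified Deligne--Lusztig variety of a twisted Coxeter element of $\bar G_I$.

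\begin{thm}[{\cite[9.10--9.11]{DL}, \cite[2.5, 2.6, 4.8]{L}}]\label{lusztig}
The variety $D_\tau$ is smooth, projective and irreducible, of dimension $|I|$. The loci $C_i=C_{i+1}$, $i\in I$, are smooth divisors with normal crossings. On their complement $D_\tau^\circ$, each $C_j$ is opposite to every $\phi$-stable chamber in the link of $\tau$.
\end{thm}

Lusztig states the last assertion for $C_0$. For $C_j$, apply it to a cyclic shift of the Coxeter element. If $C_i=C_{i+1}$, the whole gallery contains a $\phi$-stable face of cotype $I\setminus i$. So this divisor is the disjoint union of the $D_{\tau u}$, with $u$ of type $i$. Chambers of $\B$ give points.

Let $\tau$ be a face of $C$, and let $U^-\le\bar G_I$ be generated by the negative root subgroups. Two chambers $uC,u'C$ of the big cell $U^-C$ are equal or $s_i$-adjacent exactly when $u^{-1}u'$ lies in the root subgroup of $-\alpha_i$. So the open set of galleries in the big cell is
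\begin{equation}\label{cell}
V_I=\{(t,u)\in\A^I\times U^-:\ u^{-1}\phi(u)=\bar b(t)\},
\end{equation}
where the other coordinates of $t$ are zero. By Lang's theorem, $V_I\to\A^I$ is a finite \'etale Galois cover with group $(U^-)^\phi$. By Theorem \ref{lusztig}, $D_\tau^\circ$ is the preimage of $\mathbb{G}_m^I$.

Glue the $D_v$, for $v$ a vertex of $\B$, along the $D_\tau$. This gives a normal crossings scheme $D$, whose functions are the compatible families of functions on the $D_v$. Let $D_i$ be the disjoint union of the components of type $i$.

\begin{lem}\label{invariant}
A line bundle on $D_\tau$ whose class is invariant under the stabilizer of $\tau$ in $G(F)$ is numerically equivalent to a rational combination of the divisors $D_i\cap D_\tau$, $i\in I$.
\end{lem}

\begin{proof}
On $D_\tau^\circ$, a power of the bundle is the pullback of its norm to $\mathbb{G}_m^I$, hence trivial. So this power is represented by a boundary divisor. Average the divisor over $\bar G_I^\phi$, which is transitive on the boundary components of each type.
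\end{proof}

\subsection{The thickening}
\begin{thm}\label{thick}
There is a smooth formal $k$-scheme $Y$ of dimension $N$, with reduced scheme $D$, in which the $D_i$ are smooth Cartier divisors with normal crossings. The action of $G(F)$ on $D$ extends to $Y$.
\end{thm}

For a $k$-algebra $R$, let $\W(R)$ be the ring of $\cO$-Witt vectors \cite[\S1.2]{FF}, so $\W(k)=\bO$. Each element is uniquely $x=[\bar x]+V(x^\sharp)$. The Frobenius $\phi$ acts componentwise, and $\phi V=\pi$. If $\fa\subset R$ is an ideal of square zero, then $\W(\fa)$ has square zero and is killed by $\phi$. Multiplication by $x$ multiplies the $n$-th component of an element of $\W(\fa)$ by $\phi^n(\bar x)$.

We first define the changes of coordinates. The group $\cI$ acts on the projective line of chambers equal or $s_i$-adjacent to $C$, fixing $C$. In the coordinate given by $y_i$, the action is $t\mapsto\alpha t/(1+\beta t)$, with $\alpha,\beta$ regular functions on the special fibre of $\cI$. Lift $\alpha,\beta$ to $\cI$. Moving $\eta\in\cI$ to the left through $y_d,\dots,y_0$, and using the extension property at each step, we obtain morphisms $T,H$ from an open $\Omega\subset\A^N_{\bO}\times\cI$ to $\A^N_{\bO}$ and $\cI$ with
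\begin{equation}\label{TH}
b(t)\,\eta=H\,b(T),\qquad \eta^{-1}\gal(t)=\gal(T),\qquad T_i=t_i\cdot(\text{unit}).
\end{equation}
The set $\Omega(\bO)$ consists of the pairs $(t,\eta)$ for which $\eta^{-1}\gal(t)$ has the form $\gal(t')$.

Let $t\in R^N$ and $([t],\eta)\in\Omega(\W(R))$. Evaluate $T,H$ at this point, and put
\[
t\cdot\eta=\bar T,\qquad \Phi_t(\eta)=\phi(H)\,E^\phi\big(\phi[\bar T],\,T^\sharp\big)\in\cI(\W(R)),
\]
where $E^\phi$ is the Frobenius twist of $E$. For $R=k$ this says
\begin{equation}\label{Phi}
\Phi_t(\eta)=\phi\big(b([t])\,\eta\,b([t\cdot\eta])^{-1}\big).
\end{equation}
Consequently
\begin{equation}\label{cocycle}
t\cdot(\eta\eta')=(t\cdot\eta)\cdot\eta',\qquad\Phi_t(\eta\eta')=\Phi_t(\eta)\,\Phi_{t\cdot\eta}(\eta').
\end{equation}
These identities hold for all $R$. Indeed, the scheme representing $R\mapsto\cI(\W(R))$ is a limit of smooth varieties with surjective transition maps, so identities can be checked on $k$-points.

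\begin{lem}\label{rigid}
Let $J\subset R$ be a nilpotent ideal with $R/J$ reduced, and let $t\in R^N$ satisfy $t_0\cdots t_d\in J$. Then every fixed point of $\Phi_t$ over $R/J$ lifts to a unique fixed point over $R$.
\end{lem}

\begin{proof}
By induction it suffices to lift a fixed point from $R/\fa$ to $R$, where $\fa\subseteq J$ and $J\fa=0$. Lifts $\eta$ exist because $\cI$ is smooth. The elements $h=\phi(H)$ and $t''=\phi(\bar T)$ are the same for all lifts. Put $\eta(c)=hE^\phi([t''],c)$. The required fixed points then correspond to the fixed points of
\[
\Theta(c)=T\big([t],\eta(c)\big)^\sharp
\]
on a coset of $\W(\fa)^N$. We show that $\Theta^2$ is constant on this coset, which proves the lemma.

Let $M_{ji}\in R/J$ be the image of the derivative of $T_j([t],\eta(c))$ with respect to $c_i$. Changing $c$ by $e\in\W(\fa)^N$ changes $T_j$ by $\sum_i[M_{ji}]e_i$. We claim that
\begin{equation}\label{nilp}
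M_{lj}M_{ji}=0\quad\text{for all }l,j,i .
\end{equation}
It suffices to check this modulo each prime of $R/J$. There some $t_m$ vanishes. By \eqref{TH}, so do $t''_m$, $c_m$ and all the $M_{mi}$.

Consider the locus $t_m=t''_m=c_m=0$, and let $v$ be the vertex of $C$ of type $m$. On this locus, $E^\phi(t'',c)$ reduces to $1$ in the parahoric of $v$, and all chambers of $h^{-1}\gal(t)$ contain $v$. So $\eta(c)^{-1}\gal(t)$ does not depend on $c$, and neither does the morphism $T$ modulo $\pi$. Hence $M_{lj}=0$ for $j\ne m$. This proves \eqref{nilp}.

Put $\fa_j=\sum_iM_{ji}\fa$. As $c$ varies in the coset, $T_j$ is constant modulo $\W(\fa_j)$, and therefore so is $\Theta(c)_j$. By \eqref{nilp}, $[M_{lj}]$ kills $\W(\fa_j)$. Thus $\Theta^2$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thick}]
Let $Z_n=\operatorname{Spec}k[t]/(t_0\cdots t_d)^n$. A \emph{frame} of a gallery $x\in D(k)$ is a pair $(t,g)\in Z_1(k)\times G(\breve F)$ with
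\[
g^{-1}\phi(g)=b([t]),\qquad x=\phi(g)\,\gal([t]).
\]

\emph{Charts.} For $I\subsetneq[d]$, the solutions $g\in\cP_I(\W(-))$ of the first equation form a profinite \'etale $\cP_I(\cO)$-torsor over $\A^I$, by Lang's theorem. Its image in $\A^I\times\bar G_I$ is a disjoint union of translates of \eqref{cell}. So the torsor is pro-\'etale over the corresponding $D_\tau$, and its image contains $D_\tau^\circ$.

Over $t_j=0$, the condition $g\in\cP_{I\setminus j}$ is open and closed. Delete the points violating it, for all $j\in I$, and call the result $U_I$. Then $U_{I\setminus j}$ is the divisor $t_j=0$ in $U_I$. The $U_I$ therefore glue to a scheme $U$. It is pro-\'etale over both $Z_1$ and $D$, since this holds compatibly on all strata. The $G(F)$-translates of $U$ form a pro-\'etale cover of $D$, and each of their $k$-points carries a frame. Let $U_n\to Z_n$ be the unique pro-\'etale lift of $U\to Z_1$, and likewise for the translates.

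\emph{Overlaps.} Let $W=\operatorname{Spec}R_1$ be an affine open in the fibre product over $D$ of two charts, with frames $(t,g)$ and $(t',g')$. On the part of $W$ over a component of $D$, the element $g^{-1}g'$ is a Witt vector point of some $\cP_I$. It fixes $C$, so its reduction lies over the Borel subgroup. Since $\phi V=\pi$, the description of $\cI$ as a dilatation shows that $\eta=\phi(g^{-1}g')$ is a Witt vector point of $\cI$. These points agree on the intersections of components, so $\eta\in\cI(\W(R_1))$.

The two frames describe the same gallery. By \eqref{TH} and \eqref{Phi}, we get $t'=t\cdot\eta$ and $\Phi_t(\eta)=\eta$ at all $k$-points, hence on $W$.

\emph{Gluing.} Let $W_n$ and $W'_n$ be the thickenings of $W$ defined by $t$ and $t'$. By Lemma \ref{rigid}, $\eta$ extends uniquely to a fixed point over $W_n$. The map $t\cdot\eta:W_n\to Z_n$ then lifts uniquely to a map $W_n\to W'_n$ extending the identity of $W$. By uniqueness and \eqref{cocycle}, these maps satisfy the cocycle condition. In particular they are isomorphisms. They preserve the ideals $(t_i)$ by \eqref{TH}, and they are compatible with $n$ and with translation by $G(F)$.

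We obtain a sheaf of algebras $\cO_n$ on the pro-\'etale site of $D$. It is filtered by the powers of $(t_0\cdots t_d)$, with quotients locally free of rank one over $\cO_D$. By faithfully flat descent these quotients are line bundles on $D$, with no higher cohomology on affine opens. Hence $(D,\cO_n)$ is a scheme, and the limit over $n$ is a formal scheme $Y$. Its completed local rings are those of $\A^N$, with $D_i$ given by $t_i=0$.
\end{proof}

\section{Intersection numbers and sections}\label{count}
From now on, $q$ and $\mu$ refer to the original field, as in Theorem \ref{main}.

\subsection{The matrix $\Lambda$}
Let $n(\tau)$ be the number of chambers of $\B$ containing $\tau$. For a wall $\rho$ of cotype $i$, we have $D_i\cdot D_\rho=n(\rho)$. Define $\lambda_{ii}=0$ and
\begin{equation}\label{lambda}
D_j\cdot D_\rho=-n(\rho)\lambda_{ij}\qquad(j\ne i).
\end{equation}
By transitivity this does not depend on $\rho$. Let $\sigma_{ij}$ be the normalized second eigenvalue of the link of a face of cotype $\{i,j\}$.

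\begin{lem}\label{surface}
Condition (A3) holds. Moreover $\lambda_{ij}\ge0$ and $\lambda_{ij}\lambda_{ji}=\sigma_{ij}^2$. Both entries vanish if $i,j$ are not joined in the diagram of $\B$.
\end{lem}

\begin{proof}
Let $\tau$ have cotype $\{i,j\}$. The form \eqref{form} is the intersection form on the boundary curves of the surface $D_\tau$. So (A3) is the Hodge index theorem.

The space of boundary divisors is the orthogonal sum of the plane $P$ of divisors constant on each type, and the space $P'$ of divisors with mean zero on each type. By Lemma \ref{invariant}, $P$ contains an ample class. So the form is negative semidefinite on $P'$. This gives $\lambda_{ij},\lambda_{ji}\ge0$ and $\lambda_{ij}\lambda_{ji}\ge\sigma_{ij}^2$.

On $P$ the form has a positive eigenvalue and nonpositive trace, so it is nondegenerate. The coordinate $t_i$ in \eqref{cell} is a nonconstant unit on $D_\tau^\circ$. Its divisor is a nonzero vector in the kernel of the form, and hence lies in $P'$. Thus the form is not definite on $P'$, which forces $\lambda_{ij}\lambda_{ji}=\sigma_{ij}^2$.

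If $i,j$ are not joined, $D_\tau$ is a product of two curves and the boundary curves are fibres.
\end{proof}

\begin{lem}\label{perron}
The choice in Lemma \ref{choice} can be made so that $\Lambda$ has spectral radius at most $1-\mu$.
\end{lem}

\begin{proof}
The link of cotype $\{i,j\}$ is a generalized $m_{ij}$-gon with parameters $s,t\ge q$. For $m_{ij}\in\{3,4,6\}$, the Feit--Higman formula \cite{FH} gives
\[
\sigma_{ij}^2=\frac{s+t+2\sqrt{st}\cos(2\pi/m_{ij})}{(s+1)(t+1)}\le\frac{4q}{(q+1)^2}\cos^2\frac{\pi}{m_{ij}} .
\]
The inequality is monotonicity in the parameters, with $s=t$ if $m_{ij}=3$. If the diagram is a tree, $\Lambda$ is conjugate by a diagonal matrix to $(\sigma_{ij})_{i\ne j}$. For an affine diagram, the matrix $(\cos(\pi/m_{ij}))_{i\ne j}$ has spectral radius $1$. This gives the bound $2\sqrt q/(q+1)$.

Otherwise the diagram is a cycle. By the classification \cite{T}, the original group is $SL_N$ over a central division algebra, of some degree $m$. Put $r=q^m$. On each edge, $(r+1)\lambda_{ij}$ and $(r+1)\lambda_{ji}$ are positive integers with product $r$. Let $\theta\ge1$ be the product of the ratios $\lambda_{ij}/\lambda_{ji}$ around the cycle, in the appropriate direction. Diagonal conjugation makes all the ratios equal, so the spectral radius is
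\begin{equation}\label{radius}
\frac{x+y}{xy+1},\qquad x=\sqrt r\,\theta^{-1/(2N)},\quad y=\sqrt r\,\theta^{1/(2N)} .
\end{equation}
Suppose that $s_i,s_j$ are adjacent in the diagram of $\breve\B$. Then $D_\tau$ is the surface of flags $(z,\ell)$ in $\mathbb{P}^2$ with $z,\phi_r(z)\in\ell$, where $\phi_r$ is the $r$-power Frobenius. This is the blow-up of $\mathbb{P}^2$ at its $\mathbb{F}_r$-points. Its boundary curves have squares $-1$ and $-r$. So the ratio is $r^{\pm1}$, with the sign determined by which reflection comes first.

Let $m=1$ and $N\ge4$. Lemma \ref{choice} puts the two neighbours of $s_d$ first, so the four edges at these neighbours cancel. Order the other nodes so that the remaining $N-4$ edges alternate. Then $\theta=1$ for even $N$, and $\theta=q$ for odd $N$.

Let $m=1$ and $N=3$. The two edges at $s_2$ cancel, by the symmetry exchanging the types $0$ and $1$, so $\theta=q$. In all cases with $m=1$, \eqref{radius} equals $1-\mu$.

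If $m\ge2$, take $N$ consecutive nodes as representatives, ordered so that the $d$ edges between them alternate. The last edge has ratio in $[1/r,r]$. So $\theta\le r$ for odd $N$, and $\theta\le r^2$ for even $N$. Hence $y\ge x\ge r^{1/4}\ge\sqrt q$. The expression \eqref{radius} decreases in both variables, so it is at most $2\sqrt q/(q+1)$.
\end{proof}

\subsection{Counting sections}
Let $\Gamma\le G(F)$ be a cocompact lattice whose nontrivial elements move every vertex a large distance. Then $X=\GB$ is simplicial, and $\bar Y=\Gamma\backslash Y$ is a connected formal scheme, locally isomorphic to $Y$. Its strata are the $D_\tau$, $\tau\in X$.

Fix $0<\nu<\mu$. By Lemma \ref{perron} and the Perron--Frobenius theorem, there is a positive integer vector $a$ with $Aa\ge\nu a$. Put $L=\sum a_iD_i$.

\begin{lem}\label{ample}
For $\tau$ of cotype $I$, the restriction of $L$ to $D_\tau$ is ample, and
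\[
L^{|I|}\cdot D_\tau\ge|I|!\;n(\tau)\prod_{i\in I}\nu a_i .
\]
\end{lem}

\begin{proof}
We use induction on $|I|$, the case of a point being trivial. By Lemma \ref{invariant}, $L\equiv\sum_{i\in I}c_iD_i$ on $D_\tau$. Intersecting with the curves $D_\rho$ gives $A_Ic=(Aa)_I$, so $c_i\ge\nu a_i$. The inequality follows from
\[
L^{|I|}\cdot D_\tau=\sum_{i\in I}c_i\sum_{u\text{ of type }i}L^{|I|-1}\cdot D_{\tau u}.
\]
A closed subvariety of positive dimension meets the boundary, because $D_\tau^\circ$ is affine. If it is not contained in the boundary, the same expansion and induction show that its $L$-degree is positive. If it is, induction applies directly. The Nakai--Moishezon criterion gives ampleness.
\end{proof}

\begin{lem}\label{sections}
As $m\to\infty$,
\[
\dim H^0(\bar Y,\cO(mL))\ge\nu^d\,|X(d)|\,a_0\cdots a_d\;m^N-O(m^d).
\]
\end{lem}

\begin{proof}
View the divisor $L$ as a proper Cohen--Macaulay scheme of pure dimension $d$. By Lemma \ref{ample}, $\mathcal L=\cO(L)|_L$ is ample, of degree
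\[
\mathcal V=\sum_v a_{\mathrm{type}(v)}\,L^d\cdot D_v\ \ge\ N!\,\nu^d\,|X(d)|\,a_0\cdots a_d .
\]
Since $d\ge2$, Serre vanishing and duality give $H^1(\mathcal L^j)=0$ for large $|j|$. Also $H^0(\mathcal L^j)=0$ for $j\ll0$.

The sheaf $\cO(mL)/\cO(-nL)$ is filtered with quotients $\mathcal L^j$, $-n<j\le m$. So its space of sections stabilizes as $n\to\infty$, and the limit $H^0(\bar Y,\cO(mL))$ has dimension at least
\[
\sum_{j\le m}\big(h^0(\mathcal L^j)-h^1(\mathcal L^j)\big)=\mathcal V\,\frac{m^N}{N!}+O(m^d).\qedhere
\]
\end{proof}

Let $s$ be a nonzero section of $\cO(mL)$. At the point $D_\sigma$ of a chamber, write $s=t^{-ma}\sum_{z\in\mathbb{N}^N}c_zt^z$, where $t_i$ is a local equation of $D_i$. The series is nonzero, because $\bar Y$ is smooth and connected. On the orthant of $\sigma$, put
\begin{equation}\label{newton}
h_\sigma(x)=\max\{\langle ma-z,x\rangle:\ c_z\ne0\}.
\end{equation}
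Only the finitely many minimal exponents $z$ matter, and they do not depend on the choice of local equations.

\begin{lem}\label{trop}
The functions $h_\sigma$ define a convex function on $\hat X$.
\end{lem}

\begin{proof}
Let $\rho$ be a wall of cotype $i$. Let $x$ be a point of its cone whose coordinates $x_j$, $j\ne i$, are rationally independent. Along the curve $D_\rho$, filter $\cO(mL)$ by the weight $\sum_{j\ne i}z_jx_j$ of the monomials in the normal coordinates. The leading term of $s$ is a nonzero section of one of the line bundles $\cO(mL-\sum_{j\ne i}z_jD_j)|_{D_\rho}$.

As $D_\rho$ is irreducible, this section has a finite order of vanishing $z_i(\sigma)$ at each chamber $\sigma\supset\rho$. Let $z(\sigma)$ be the resulting vector in $\mathbb{N}^N$. Near $x$ we have $h_\sigma=\langle ma-z(\sigma),\cdot\rangle$. So the $h_\sigma$ agree on $\rho$. They then agree on all common faces, since the chambers containing a face are connected through the walls containing it. Finally, by \eqref{lambda},
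\[
\sum_{\sigma\supset\rho}\partial_{n_i}h_\sigma(x)=\Big(mL-\sum_{j\ne i}z_jD_j\Big)\cdot D_\rho-\sum_{\sigma\supset\rho}z_i(\sigma).
\]
This is nonnegative, because the number of zeros of a nonzero section equals the degree of the bundle.
\end{proof}

\subsection{Proofs}
\begin{proof}[Proof of Theorem \ref{main}]
A lower bound on the overlap of a finite cover gives the same bound for the base, by pulling back maps. The group $\Gamma$ is finitely generated, and the quotient of $G(F)$ by the image of its simply connected cover is abelian of finite exponent. Finitely generated linear groups are residually finite. So, passing to a finite cover, we may assume that $G$ is simply connected and that $\Gamma$ is as in the previous subsection.

Condition (A1) holds for the links by the Solomon--Tits theorem. It holds for $X$ by the theorem of Garland and Casselman: $H^j(\Gamma;\R)=0$ for $0<j<d$, for every residue field (\cite{Cs}, \cite[Ch.~XIII]{BW}). Condition (A2) holds by the choice of $a$, and (A3) by Lemma \ref{surface}.

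Let $S$ be a set of fewer than $\epsilon_d\,\nu^d|X(d)|$ chambers. At each $\sigma\in S$, require that $c_z=0$ whenever $\sum z_i/a_i\le mN$. This imposes
\[
|S|\,\frac{N^N}{N!}\,a_0\cdots a_d\;m^N+O(m^d)
\]
linear conditions on $H^0(\bar Y,\cO(mL))$. Since $N^N/N!=1/\epsilon_d$, Lemma \ref{sections} gives a nonzero solution for large $m$. Its function \eqref{newton} is convex by Lemma \ref{trop}. It is negative at $o_\sigma$ for $\sigma\in S$, because $\langle ma-z,o\rangle=mN-\sum z_i/a_i$.

Theorem \ref{criterion} now gives $c_{top}(X)\ge\epsilon_d\,\nu^d$. Let $\nu$ tend to $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
1) We have $q^{1/3}\le\kappa\le q^{1/2}$, so $\mu\ge1-(2^{1/3}+2^{2/3})/3>1/20$. Also $\epsilon_d\ge e^{-d}$ and $20e<55$.

2) As $\mu=1-O(q^{-1/3})$, only the upper bound remains. We use a random placement of the vertices; compare the upper bound in \cite{FGLNP}. By \cite{BMN}, there is an $n$-point set $P\subset\R^d$ such that no point lies in more than $(n/N)^N+O(n^d)$ of the $d$-simplices it spans. Send the vertices of $X$ independently and uniformly to $P$.

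The fraction of chambers covering a given point has mean at most $\epsilon_d+O(1/n)$. Its variance is at most the probability that two random chambers share a vertex. This is at most $\sum_i1/|X_i|$, where $X_i$ is the set of vertices of type $i$. The sum tends to zero as $X$ grows in a fixed building, and also as $q\to\infty$, since $|X_i|\ge q+1$.

The number of points to be tested depends only on $P$. By Chebyshev's inequality, some placement covers every point by a fraction of at most $\epsilon_d+O(1/n)+o(1)$ of the chambers. A small perturbation makes the placement injective and, by compactness, does not increase the maximal fraction. Let $n\to\infty$.
\end{proof}

\begin{rem}
If $\Gamma$ does not act freely, apply Theorem \ref{main} to a torsion-free subgroup of finite index. The same bound follows, with each chamber of the quotient weighted by the reciprocal of the order of its stabilizer.
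\end{rem}

\begin{thebibliography}{FGLNP}\small
\bibitem[AB]{AB} K. Adiprasito, A. Bj\"orner, \emph{Morse theory and Lefschetz properties on smooth tropical varieties}, arXiv:1401.7301.
\bibitem[AHK]{AHK} K. Adiprasito, J. Huh, E. Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. 188 (2018).
\bibitem[B]{B} I. B\'ar\'any, \emph{A generalization of Carath\'eodory's theorem}, Discrete Math. 40 (1982).
\bibitem[BMN]{BMN} B. Bukh, J. Matou\v{s}ek, G. Nivasch, \emph{Stabbing simplices by points and flats}, Discrete Comput. Geom. 43 (2010).
\bibitem[BP]{BP} O. B\"ultel, G. Pappas, \emph{$(G,\mu)$-displays and Rapoport--Zink spaces}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[BT]{BT} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES 60 (1984).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
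\bibitem[Ca]{Ca} D. Cartwright, \emph{Tropical complexes}, arXiv:1308.3813.
\bibitem[Cs]{Cs} W. Casselman, \emph{On a $p$-adic vanishing theorem of Garland}, Bull. AMS 80 (1974).
\bibitem[DD]{DD} Y. Dikstein, I. Dinur, \emph{Coboundary and cosystolic expansion without dependence on dimension or degree}, arXiv:2304.01608.
\bibitem[DJ]{DJ} J. Dymara, T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).
\bibitem[DKW]{DKW} D. Dotterrer, T. Kaufman, U. Wagner, \emph{On expansion and topological overlap}, arXiv:1506.04558.
\bibitem[DL]{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[E]{E} S. Evra, \emph{Finite quotients of Bruhat--Tits buildings as geometric expanders}, arXiv:1503.08626.
\bibitem[EK]{EK} S. Evra, T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, arXiv:1510.00839.
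\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[FGLNP]{FGLNP} J. Fox, M. Gromov, V. Lafforgue, A. Naor, J. Pach, \emph{Overlap properties of geometric expanders}, arXiv:1005.1392.
\bibitem[FH]{FH} W. Feit, G. Higman, \emph{The nonexistence of certain generalized polygons}, J. Algebra 1 (1964).
\bibitem[G]{G} M. Gromov, \emph{Singularities, expanders and topology of maps, Part 2}, Geom. Funct. Anal. 20 (2010).
\bibitem[Ga]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[GH]{GH} U. G\"ortz, X. He, \emph{Basic loci of Coxeter type in Shimura varieties}, Camb. J. Math. 3 (2015).
\bibitem[GO]{GO} Z. Grinbaum-Reizis, I. Oppenheim, \emph{Curvature criterion for vanishing of group cohomology}, Groups Geom. Dyn. 16 (2022).
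\bibitem[HV]{HV} U. Hartl, E. Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. 656 (2011).
\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan, A. Lubotzky, \emph{Ramanujan complexes and bounded degree topological expanders}, arXiv:1408.6351.
\bibitem[L]{L} G. Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976).
\bibitem[N]{N} Norin, 2026, cited as reported in \S7 of \emph{Asymptotically sharp bounds for the number of Tverberg partitions}, arXiv:2612.22686.
\bibitem[O]{O} I. Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders, Part II: Mixing and geometrical overlapping}, Discrete Comput. Geom. 64 (2020).
\bibitem[T]{T} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33 (1979).
\bibitem[Z]{Z} T. Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).
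\end{thebibliography}
\end{document}
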